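\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\O{{\cal O}}
\def\T{{\cal T}}
\def\g{{\mathfrak g}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Root Numbers and Selmer Ranks of Elliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
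\maketitle

\begin{abstract}
We prove the $p$-parity conjecture for elliptic curves. For every elliptic curve over a number field and every prime $p$, the root number gives the parity of the corank of the $p^\infty$-Selmer group. The same is proved for principally polarized abelian varieties with good ordinary reduction above $p$. No finiteness of Tate--Shafarevich groups is assumed.
\end{abstract}

\section{Introduction}

Let $A$ be an abelian variety over a number field $K$ and let $p$ be a prime. Write $W(A/K)=\pm1$ for the root number, defined unconditionally as a product of local $\epsilon$-constants, and $\rk_p(A/K)$ for the corank of the $p^\infty$-Selmer group. The conjecture of Birch and Swinnerton-Dyer and the finiteness of the Tate--Shafarevich group together predict that
\begin{equation}\label{parity}
(-1)^{\rk_p(A/K)}=W(A/K).
\end{equation}
This is the $p$-parity conjecture.

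Glass \cite{Gl} computes signs of $\epsilon$-constants of arithmetic surfaces, and takes his examples from elliptic curves. Here we prove that the root number of an elliptic curve has the arithmetic meaning expected of it.

\begin{theorem}\label{main}
Equation (\ref{parity}) holds for every elliptic curve over every number field and every prime $p$.
\end{theorem}

\begin{theorem}\label{ord}
Equation (\ref{parity}) holds, for any prime $p$, if $A$ is principally polarized and has good ordinary reduction at the places above $p$.
\end{theorem}

We do not treat higher-dimensional $A$ with other reduction at $p$.

The proof replaces the curve by a $p$-adically close symplectic representation $V$ of $G_\Q$ with large image and distinct Hodge--Tate weights. This does not change the truth of (\ref{parity}). We show that $V$ is potentially automorphic, although its reduction is very degenerate. For automorphic representations an Eisenstein congruence shows that root number $-1$ forces odd Selmer rank. Quadratic twisting and an induction theorem then finish the argument.

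Section 2 reviews earlier work and states the results that we use. Section 3 contains the proofs, and Section 4 gives consequences and an example.

\section{Background}

The following theorem is due to Monsky, Nekov\'a\v r, Kim and T.~and V.~Dokchitser. Its last case was settled by Green and Maistret; see \cite{DD,Ne,GM}.

\begin{theorem}\label{totreal}
Equation (\ref{parity}) holds for elliptic curves over totally real fields.
\end{theorem}

Over a general field, (\ref{parity}) was known for curves with a $p$-isogeny \cite{Ce}. It was also known under finiteness hypotheses on Tate--Shafarevich groups \cite{DD}. Recent work such as \cite{BKNO,GJS} transfers the conjecture between congruent representations.

Our coefficients lie in a large finite extension of $\Q_p$, with integers $\O$ and uniformizer $\varpi$. The cyclotomic character $\omega$ has Hodge--Tate weight $1$, and $c$ denotes complex conjugation. Homomorphisms to $\GSp_{2n}$ always have multiplier $\omega$. We put $\g=\mathfrak{sp}_{2n}(\O)$. It is spanned by the maps $v\otimes v:x\mapsto\langle v,x\rangle v$ with $v\in\Z_p^{2n}$ primitive. The congruence subgroups of level $p^k$ in $\Sp_{2n}(\Z_p)$ and $\Sp_{2n}(\O)$ are $\Gamma(k)$ and $\Gamma_\O(k)$.

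\begin{definition}
Let $V:G_F\to\GSp_{2n}(\O)$ be almost everywhere unramified and de Rham. Suppose it is pure, meaning that all its Weil--Deligne representations are pure of weight $-1$. Let $W(V/F)$ be the product of its local root numbers. A real place contributes $(-1)^{\sum w}$, summed over the positive Hodge--Tate weights $w$. Put
$$\delta(V/F)=(-1)^{\dim H^1_f(F,V)}\,W(V/F).$$
\end{definition}

The sign $\delta$ is multiplicative in $V$ and invariant under induction. Equation (\ref{parity}) says that $\delta(V_pA/K)=1$.

Below, ``automorphic'' means attached to a regular algebraic polarizable cuspidal representation of a general linear group over a totally real or CM field. We suppress the Tate twists needed to match normalizations. We use the following results.

\begin{enumerate}
\item[(a)] Automorphic Galois representations satisfy local-global compatibility and purity at all finite places \cite{Ca}. For representations that stay irreducible, automorphy ascends and descends through solvable extensions. It also passes from an induced representation to the inducing one \cite[\S2.2]{BLGGT}.

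\item[(b)] A pure, regular, odd, polarized compatible system becomes a sum of automorphic systems over an extension which is Galois over a given subfield and linearly disjoint from a given finite extension. An automorphic system has irreducible members \cite{PT}.

\item[(c)] If $V$ is symplectic and automorphic over a totally real $F$, with Zariski dense image, then $H^1_f(F,\mathfrak{sp}(V))=0$ \cite{NT}.

\item[(d)] Arthur's multiplicity formula holds for odd orthogonal groups that are compact at infinity and split at all finite places \cite{Ar,Ta}. (The remaining inputs to \cite{Ar} are supplied by the preprints \cite{AGI,HD}.) For a parameter $\Pi\boxplus\Sigma$ with $\Pi$ cuspidal, $\dim\Sigma=2$ and $s=(1,-1)$, it says that a member $\pi$ of the packet is automorphic if and only if
$$\prod_v\langle s,\pi_v\rangle=\begin{cases}1&\Sigma\text{ cuspidal},\\ \epsilon(\frac12,\Pi)&\Sigma=1[2].\end{cases}$$
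The archimedean factors depend only on the position of the weights of $\Sigma$ among those of $\Pi$.

\item[(e)] Let $G$ be a general linear or symplectic group. The generic fibre of a local lifting space at $v\nmid p$ is smooth of dimension $\dim G$ wherever $H^2(F_v,\ad)=0$, for instance at pure points. The potentially crystalline spaces with distinct weights are smooth of dimension $\dim G+[F_v:\Q_p]\dim G/B$ \cite{BG}.

\item[(f)] Let $\mathfrak X$ be a finite Galois-stable set of points on a geometrically connected smooth projective curve over a number field. For each place let $E_v$ be a Galois-stable set of local points bounded away from $\mathfrak X$. Suppose that almost every $E_v$ consists of the points not reducing to $\mathfrak X$. Suppose each other $E_v$ is an affinoid domain, the set of rational points of a disc, or a real interval. If the Green's matrix is negative definite, then some algebraic point has all its conjugates in every $E_v$ \cite[Theorem 0.3]{Ru}.
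\end{enumerate}

Several of our methods are borrowed. The lifting argument adapts the methods of Ramakrishna and Khare--Larsen--Ramakrishna, in the relative form of \cite{FKP}. The comparison of Selmer groups follows \cite{KMR,PR}. Proving automorphy by close approximation is an idea of Thorne \cite{Th}, who treats $\GL_2$. Hypergeometric families and Harris's tensor product trick are used as in \cite{BLGGT}. Obtaining Selmer classes from the sign $-1$ goes back to Bella\"\i che--Chenevier \cite{BC} and Skinner--Urban \cite{SU}.

\section{Main Results}

\subsection{Reduction to One Representation of $G_\Q$}\label{red}

Fix an elliptic curve $E/K$ and put $d=[K:\Q]$. Choose a prime $b\equiv3\pmod4$ such that $p$ splits in $\Q(\sqrt{-b})$ and $r=(b-1)/2$ exceeds $d+1$. Then choose $n>8d+r$ such that
$$n\equiv3\pmod 4,\qquad (n,p(p^2-1))=1,\qquad a:=2n+2-b\text{ is prime to }pb.$$

We need four auxiliary objects.
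\begin{itemize}
\item A totally real field $K'$ with $K'\otimes\Q_p\cong K\otimes\Q_p$.
\item An anticyclotomic $\Z_p^\times$-valued character $\psi$, with weights $\pm1$, of an imaginary quadratic field in which $p$ splits. For odd $p$ use $\Q(\sqrt{1-p})$, whose class number is less than $p$. For $p=2$ use the character of a curve with complex multiplication by $\Q(\sqrt{-7})$, divided by its conjugate. Let $\psi_\p$ be the local component of weight $1$.
\item A product $B$ of $n-8d$ elliptic curves over $\Q$ with good ordinary reduction at $p$.
\item An elliptic curve $E'/K'$ with $j(E')\in\O_{K'}[1/p]$, which is $p$-adically close to $E$. How close will be decided at the end.
\end{itemize}
Put
$$V_0=\Ind V_pE\ \oplus\ (\Ind V_pE')^{3}\ \oplus\ (\Ind V_pE'\otimes\Ind\psi)^{2}\ \oplus\ V_pB .$$
This is a pure representation $G_\Q\to\GSp_{2n}(\Z_p)$. By Theorem \ref{totreal}, $\delta(V_0/\Q)=\delta(V_pE/K)$. We can arrange the following.

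\begin{enumerate}
\item[(H1)] At each $\ell\ne p$ the monodromy operator has square zero and rank $0$ or $r$. The rank is $r$ if $\ell\mid ab$.
\item[(H2)] The commutator subgroup of $G_\Q$ contains an element $g_0$ with residual eigenvalues $\alpha,\alpha^{-1},1,\dots,1$, where $\alpha\neq\alpha^{-1}$. If $p=2$, the form $\langle x,cy\rangle$ is odd.
\item[(H3)] The image contains a scalar $z$ of infinite order that does not depend on $E'$.
\end{enumerate}

For (H1), prescribe the denominators of the $j$-invariants of $r$ factors of $B$ and make the others integral. For (H2), give the last factor negative discriminant. By Hilbert irreducibility, choose it to have image $\SL_2(\Z_p)$ over the field cut out by the other data. The Frattini subgroup of a compact $p$-adic Lie group is open, so this is a finite condition.

Likewise take $j(E')$ in the Hilbert set where the joint image on all the curves is the generic one, up to quadratic twist. By Bogomolov's theorem \cite{Bo} that image contains a fixed scalar of infinite order, given by some $g$. Then $g^2cg^2c^{-1}$ gives (H3).

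Let $U$ be the restriction of $\Ind V_pE$ to $G_{\Q_p}$. As $E'$ approaches $E$, the restriction of $V_0$ approaches
$$V^\flat=U^4\oplus(U\psi_\p)^2\oplus(U\psi_\p^{-1})^2\oplus V_pB .$$
Its root number and its subspace $H^1_f$ converge too, by local constancy of root numbers and Kummer images. After extending scalars, $V^\flat$ has a Lagrangian subrepresentation
$$P=U^2\oplus(U\psi_\p)^2\oplus\bigoplus_i\chi_i,$$
where the $\chi_i$ are the weight one characters in $V_pB$.

We say that two potentially crystalline representations are \emph{linked} if, over a finite extension, they are joined by a chain of crystalline families over irreducible affinoids. The \emph{weight vector} of a character is its list of labelled Hodge--Tate weights.

\begin{lemma}\label{target}
For a suitable $\O$ there are $V^\sharp:G_{\Q_p}\to\GSp_{2n}(\O)$, arbitrarily close to $V^\flat$, with these properties.
\begin{enumerate}
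\item[(P1)] $V^\sharp$ is potentially crystalline with distinct weights. It has a Lagrangian subrepresentation $V^+$, close to $P$, whose weights are at least $2$.
\item[(P2)] $V^\sharp$ is linked to a sum of characters with weight vectors $w_i$ and $w_i-h$ $(1\le i\le n)$, for an integer $h\geq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\mid p$. If $E$ has potentially good reduction at $v$, then $V_pE$ is linked to a sum of characters. This is \cite[Lemma 1.4.3]{BLGGT} in the ordinary case and follows from Kisin's connectedness theorems \cite{Ki} otherwise.

In the remaining case $V_pE$ is, up to twist, given by a class in $H^1(K_v,\Q_p(1))$ whose cup product with the unramified class is nonzero. By the implicit function theorem the class deforms along a family of unramified twists of $\omega^{1+k}$. For integers $k\geq1$ this gives crystalline ordinary representations close to $V_pE$.

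Twist these representations by crystalline characters of $K_v$ with distinct and highly divisible weights, and induce. We obtain $Y$ close to $U^2$. Put
$$V^+=\Big(Y\oplus Y^\vee\omega\psi_\p\oplus\bigoplus_i\chi_i\omega^{s_i}\Big)\otimes\omega^s,$$
where the $s_i$ form a set symmetric about $0$, and $s$ is large. All these integers are highly divisible and are chosen to make the weights distinct. The extension classes in $V_pB$ deform, since the relevant $H^0$ and $H^2$ vanish. The weight vectors of $V^+$ are symmetric about $1+s$, which gives (P2) with $h=2s+1$.
\end{proof}

\subsection{Lifting to Regular Weight}

Call a lift of $G_{\Q_q}$ \emph{special} if arithmetic Frobenius has $q$ as a simple eigenvalue and inertia acts by transvections along the eigenvector. Special lifts form a smooth space of dimension $\dim\g$.

\begin{proposition}\label{lift}
Let $N_0$ be large in terms of $z$, and let $N_1\geq2N_0$. Suppose that $V_0$ and $V^\sharp$ agree on $G_{\Q_p}$ modulo $p^{2N_1}$. Then there is $V:G_\Q\to\GSp_{2n}(\O)$ such that:
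\begin{enumerate}
\item $V\equiv V_0 \bmod p^{N_0}$, and $V\bmod p^{N_1}$ has values in $\GSp_{2n}(\Z/p^{N_1})$.
\item The image contains $\Gamma(N_0+2)$ and a scalar congruent to $z$ modulo $p^{N_0}$.
\item At $p$, $V$ satisfies (P1) and (P2). Up to conjugation by $\Gamma_\O(N_0)$, it is as close as we wish to $V^\sharp$ at $p$, and to $V_0$ at $\infty$ and the other ramified primes of $V_0$.
\item Elsewhere $V$ is unramified outside a finite set of at least two primes. At these it is special and trivial modulo $p^{N_0}$.
\end{enumerate}
\end{proposition}

We first prove a lemma of a kind that goes back to Shafarevich.

\begin{lemma}\label{shaf}
Let $e\geq3$ be a power of $p$ and $M$ a finite $G_\Q$-module killed by $e$. Let $\Omega_0\subset\Omega$ be finite Galois extensions of $\Q$, where $\Omega_0$ splits $M$ and $\mu_e$. Let $\Sigma$ be a finite set containing $p$, $\infty$ and the primes ramified in $\Omega$. Suppose $q_0\in\Sigma$ splits in $\Omega_0$ and its inertia groups consist of $e$-th powers in $\Gal(\Omega/\Omega_0)$. Let $g$ be an $e$-th power in that group and let $X\in M$.

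Then some class in $H^1(\Q,M)$ vanishes at $\Sigma-\{q_0\}$, is unramified at $q_0$ with value $2X$ on Frobenius, and is unramified elsewhere except at two primes. These have Frobenius $g$ in $\Omega$, and the class maps their decomposition groups into $\Z X$.
\end{lemma}

\begin{proof}
We choose inductively primes $\q_i$ of $\Omega_0$, of degree one over distinct primes outside $\Sigma$ and with Frobenius $g$. We also choose $\pi_i\in\Omega_0^\times$ with divisor $\q_i$ modulo $e$. Put $A_i(\sigma)=(\pi_i/\sigma\q_i)_e$ for $1\ne\sigma\in\Gal(\Omega_0/\Q)$. We require that:
\begin{itemize}
\item $\pi_j$ is a local $e$-th power above $\Sigma$, except at one fixed place above $q_0$, where it is a unit with a fixed primitive residue symbol;
\item $(\pi_j/\sigma\q_i)_e=A_i(\sigma)^{-1}$ for $i<j$ and $\sigma\neq1$.
\end{itemize}
By class field theory this is a condition on the Frobenius of $\q_j$ in an abelian extension of exponent $e$. On the intersection of that extension with $\Omega$, both this condition and $g$ are trivial. So Chebotarev's theorem supplies $\q_j$.

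Reciprocity gives $A_i(\sigma)=\sigma A_i(\sigma^{-1})$, and then $(\pi_i/\sigma\q_j)_e=A_i(\sigma)^{-1}$. Choose $i<j$ with $A_i=A_j$. Then $\pi_i\pi_j$ is an $e$-th power at $\sigma\q_i$ and $\sigma\q_j$ for all $\sigma\ne1$. Tensor its Kummer character with $X$ and corestrict to $\Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
A \emph{solution of level $k$} is a homomorphism $\rho:G_\Q\to\GSp_{2n}(\O/p^k)$, together with characteristic zero local lifts at a finite set $\Sigma$ containing $p$, $\infty$ and the ramified primes. In Steps 1 and 2, lifts already chosen change only by conjugation.

Start with $V_0$ and its own local restrictions. Add a prime $\ell_1$ whose Frobenius is very close to $z$, with the scalar $\sqrt{\ell_1}$ as its lift. Put $C_0=v_p(\ell_1-1)$ and $j=2C_0+8$.

\smallskip\noindent\emph{Step 1: enlarging the image.} Take a solution of level $k+j$ with $k\geq j$. Apply Lemma \ref{shaf} with $M=p^k\g/p^{k+j}\g$, with $\Omega$ cut out by $\rho$, and with $g=1$. Take $X$ to be a multiple of some $v\otimes v$, and $q_0$ a new prime split in $\Omega$. Multiply $\rho$ by the resulting cocycle. The product has special lifts at the two new ramified primes.

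Repeating this for generators $X$, we make the image contain $\Gamma_\O(k+1)$ modulo $p^{k+j}$. Taking $p$-th powers shows that later solutions also contain this group. The same works over $\Z_p$, as does the next step.

\smallskip\noindent\emph{Step 2: raising the level.} Suppose Step 1 has been done and the level is now $k$. Fix $\gamma$, a scalar in the image times an element of $\Gamma(N_0+j)$, which is close to $1$ and has its multiplier as an eigenvalue, and is otherwise generic. Each primitive $v$ is the corresponding eigenvector of a conjugate $\gamma_v$ in the image.

Let $M=p^{k-C_0}\g/p^{k+1}\g$. Consider lifting $\rho\bmod p^{k-C_0}$ to level $k+1$ with the given local lifts. By Poitou--Tate duality the obstruction is a functional $\lambda$ on $H^1(G_{\Q,\Sigma},M^*(1))$. It equals $p^{C_0}$ times the obstruction to lifting $\rho$ itself to level $k+C_0+1$.

Let $\Omega$ be cut out by $\rho$ and $\mu_{p^{k+1}}$. Frobenius at $\ell_1$ is central in $\Gal(\Omega/\Q)$ and acts on $M^*(1)$ by $\ell_1$. So $p^{C_0}$ kills the classes inflated from that group, and $\lambda$ vanishes on them. Hence $\lambda$ is a sum of functionals
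$$\phi\longmapsto\langle\phi(\tau),X\rangle=\langle\phi(\sigma\tau),X\rangle-\langle\phi(\sigma),X\rangle ,$$
with $\tau\in G_\Omega$, $X$ a multiple of some $v\otimes v$, and $\sigma$ mapping to $\gamma_v$. Choose primes with Frobenius $\sigma\tau$ and $\sigma$, and let inertia act there by $1\pm X$. This cancels $\lambda$.

At the new primes, Frobenius differs from that of a special lift by an element of $M$. This element lies in $2M'$, where $M'=p^{k-C_0-1}\g/p^{k+1}\g$. Remove it by Lemma \ref{shaf} for $M'$, one multiple of $v\otimes v$ at a time, with $g=\gamma_v$. The hypotheses on $e$-th powers hold because the image contains a much larger congruence subgroup. We now have a solution of level $k+1$.

\smallskip\noindent\emph{Step 3: the order of the steps.} Do Step 1 over $\Z_p$ with $k=N_0$, and Step 2 over $\Z_p$ up to level $N_1+j$. Replace the lift at $p$ by $V^\sharp$. Do Step 1 over $\O$ with $k=N_1$, and then Step 2 up to any desired level $k$.

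\smallskip\noindent\emph{Step 4: an exact solution.} Each local lift is a smooth point of a local space. We use potentially crystalline lifts at $p$, special or unramified lifts at the added primes, and all lifts at the other places. Let $Z_v$ be the module of integral tangent cocycles. It is saturated and contains the coboundaries. Its rank is $\dim\g$, plus $n^2$ at $p$ and minus $n^2$ at $\infty$.

All but boundedly many of the lifts are close to conjugates of $\gamma$. So the implicit function theorem holds at all $v\in\Sigma$ with a constant independent of $k$. We write $O(1)$ for such constants, and take $J$ large and $k$ much larger than $J$. Let $\Sel$ and $\Sel^*$ be the Selmer and dual Selmer groups of $\g/p^J$ for the conditions $Z_v$.

It suffices to arrange that $p^{J-1}\Sel^*=0$. Then, as in Step 2, there is no obstruction to lifting $\rho\bmod p^{k-J+1}$ to level $k+1$ within the local spaces. This uses no new primes, so we can iterate and pass to the limit.

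Suppose both groups contain classes of order greater than $p^{2J/3}$. The image contains a fixed open subgroup, so its cohomology with these coefficients is killed by $p^{O(1)}$. Also $\g$ is absolutely irreducible in characteristic zero. By Chebotarev's theorem there is then a prime with Frobenius $\gamma$ at which the two classes violate the special condition and its dual by elements of order at least $p^{2J/3-O(1)}$.

Add this prime. In units of the length of $\O/p$, duality shows that the length of $\Sel^*$ falls by at least $2J/3-O(1)$ and rises by at most $J/3+O(1)$. So after finitely many steps one of the two groups is killed by $p^{2J/3}$.

Suppose it is $\Sel$. By the Greenberg--Wiles formula, the difference between the lengths of the two Selmer groups of $\g/\varpi^i$ is constant for $i>O(1)$. On both sides, the Selmer cocycles modulo $\varpi^i$ are the $\varpi^i$-torsion in those modulo $p^J$. So the two modules of cocycles have equally many cyclic factors of order greater than $p^{2J/3}$. That number is $\dim\g$, and the coboundaries account for it. Hence $p^{2J/3+O(1)}$ kills $\Sel^*$, as required.

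Finally, (P1) and (P2) are open conditions on the potentially crystalline space.
\end{proof}

\subsection{Comparison of Signs}

\begin{proposition}\label{signs}
Let $N_0$ be large in terms of $z$ and $V^\flat$, and let all the local approximations be close enough. If $V$ is pure, then $\delta(V/\Q)=\delta(V_0/\Q)$.
\end{proposition}

\begin{proof}
Let $T$ be the lattice in either representation. Let $\ell_j$ be the length of the Selmer group of $T/\varpi^j$, for the local conditions $F_v$ propagated from $H^1_f$. Fix $j$ large in terms of $z$ and $V^\flat$, with $N_0$ much larger.

The group $H^0(\Q,V/T)$ is killed by $z-1$. The generalized Cassels--Tate pairing is skew-symmetric \cite{Fl,MS}, so cyclic factors not killed by $2$ occur in pairs. Hence
$$\ell_{j+1}-\ell_j\equiv\dim H^1_f(\Q,V)\pmod2 .$$

Consider the group $T/2\varpi^j\times(\O/2\varpi^j)(1)$ with law twisted by $\langle\,,\rangle$, and divide it by $\varpi^jT$. This is a central extension of $T/\varpi^j$. Its connecting map is a quadratic refinement of the cup product \cite{PR}, and it is the same for $V$ and $V_0$. It sends the reduction of $x\in H^1(T)$ to $x\cup x$. So the local conditions are Lagrangian for it, and so is the image of global cohomology.

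For three Lagrangians $X,Y,Z$, the module $((X+Y)\cap Z)/(X\cap Z+Y\cap Z)$ has a perfect alternating pairing, and so has even length. As in \cite{KMR}, this gives
$$\ell_j(V)-\ell_j(V_0)\equiv\sum_v\operatorname{length}\,F_v(V_0)/(F_v(V_0)\cap F_v(V))\pmod2 .$$
We compare the growth in $j$ of each term with the ratio of the local root numbers.

At a special prime, purity forces nontrivial monodromy. So $V$ is the sum of the split Steinberg representation and an unramified one, and its root number is $-1$. Here $F_v(V)$ consists of the coboundaries of those $x\in V$ that are invariant modulo $T$. Taking $x$ fixed by Frobenius shows that its ramified part is free of rank one. The term is therefore $j$.

At the other finite places away from $p$, the local conditions agree and so do the root numbers. The local conditions also agree at $\infty$.

At $p$, let $m_0$ be the number of nonpositive weights of $P$. The subspace $H^1_f(V)=H^1(V^+)$ is close to $H^1(P)$. The latter meets $H^1_f(V^\flat)$ in codimension $m_0$. So the term is $m_0j$ plus a constant.

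Regard determinants as characters of $\Q_p^\times$. The formula $\epsilon(P)\epsilon(P^*(1))=\det\mathrm{WD}(P)(-1)$ shows that the root numbers at $p$ and $\infty$ have product $(-1)^{m_0}\det P(-1)$ for $V_0$. For $V$ the product is $\det V^+(-1)=\det P(-1)$. So the signs match everywhere.
\end{proof}

\subsection{Patching Near a Point}\label{patch}

Let $F$ be totally real. We treat two cases together.
\begin{itemize}
\item In the \emph{unitary case} we use a definite unitary group in $m$ variables for a CM extension $F'/F$. Here $\rho$ is an odd polarized representation of $G_{F'}$, extended to $G_F$ as in \cite{CHT}.
\item In the \emph{orthogonal case} we use a definite $\SO_{2n+1}$, $\rho$ is symplectic, and $F'=F$.
\end{itemize}
Fix a small level, which is hyperspecial outside a finite set $S$ of places split in $F'$. We use forms of one fixed weight and put $\Lambda=\O$ and $\nu=0$. In the unitary case we may instead use ordinary forms \cite{Ge}. Then $\Lambda$ is the Iwasawa algebra in $\nu=m[F:\Q]$ variables.

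A \emph{Taylor--Wiles datum} is a pair $(\sigma,e)$. Here $\sigma\in G_{F'(\mu_{p^\infty})}$, and $e$ is the projector of $\rho(\sigma)$ belonging to a set of residual eigenvalues. In the orthogonal case this set is one simple eigenvalue $\alpha\ne\alpha^{-1}$.

Given a finite list $Q$ of data, choose for each $j$ places $q$ with norm $1$ modulo $p^j$ whose Frobenius elements approach the $\sigma$. At $q$ take the parahoric subgroup with a Levi block of size $\operatorname{rank}e$. Shrink it by the $p$-part $\Delta_q$ of the determinant on that block. Localize the space of forms at $\bar\rho$ and at the eigenvalues of $e$. The result $M_j$ is free over $\Lambda[\prod\Delta_q]$.

The residual eigenvalues of $e$ do not occur in the other block, so the blocks are unlinked. A local component contributing to $M_j$ is therefore irreducibly induced from a spherical representation twisted by a character of $\Delta_q$, and it contributes one vector. So the rank of $M_j$ does not depend on $j$. On irreducible Galois representations, inertia acts by that character on the block, by its inverse on the dual block in the orthogonal case, and trivially on the rest.

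Consider the maximal pro-$p$ extension of the field of $\bar\rho$ that is unramified outside $S$ and these places. Its Galois group over $F$ has a bounded number of generators. So all these groups are quotients of one free profinite group ${\cal F}$ of finite rank. Along an ultrafilter the kernels converge and define a quotient $G_\infty$ of ${\cal F}$. The $M_j$ converge to a finite free $\Lambda[[\Z_p^Q]]$-module, on which the pseudodeformation ring of ${\cal F}$ acts. Let $\T$ be its support. Freeness and bounded rank give the following.

\begin{enumerate}
\item[(T1)] Every component of $\T$ is finite and surjective over $\operatorname{Spec}\Lambda[[\Z_p^Q]]$.
\item[(T2)] In a classical weight, the points over a finite order character of $\Z_p^Q$ are the limits of automorphic points with that character. Such points are Zariski dense. Those over the trivial character are automorphic.
\item[(T3)] The irreducible points of $\T$ are representations of $G_\infty$. They satisfy the local conditions at $S$ and $Q$, since these are Zariski closed \cite{WE}.
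\end{enumerate}

For the rest of this subsection we are in the unitary case, with crystalline conditions at $p$ if the weight is fixed. The \emph{local datum} of a representation consists of its framed restrictions at $S$, together with its ordered diagonal characters at $p$ in the ordinary case. Let $X$ be the space of local data.

Call a point of $X$ \emph{regular} if $H^2(F_v,\ad)=0$ for $v\nmid p$ and, in the ordinary case, the characters are distinct with no ratio $\omega$. At such a point $X$ is smooth of dimension
$$D=|S|m^2+[F:\Q]m(m-1)/2+\nu.$$
One datum is \emph{$N$-linked} to another if they are joined by a chain of irreducible families in $X$, all congruent to $\rho$ modulo $p^N$, whose first point and junction points are regular.

We say that $\rho$ is \emph{$C$-large} if the following two conditions hold.
\begin{itemize}
\item Some $g\in G_{F'}$ has $\rho(g)$ scalar and $v_p(\omega(g)-1)\le C$.
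\item The projectors of the Taylor--Wiles data span a module containing $p^CM_m(\O)$.
\end{itemize}
In the second condition we may confine the $\sigma$ to a normal subgroup of index prime to $p$.

\begin{proposition}\label{close}
Let $\rho$ be $C$-large. There are a constant $C'$, depending only on $C$, and a list $Q$, which may be enlarged freely, such that the following holds for all $N\geq C'$.

Suppose $\T$ has a point congruent to $\rho$ modulo $p^{N+C'}$ whose local datum is $(N+C')$-linked to $y$. Then $\T$ has a point congruent to $\rho$ modulo $p^N$ with local datum $y$. If $y$ is the datum of $\rho$, then $\rho\in\T$.
\end{proposition}

\begin{proof}
The dual Selmer group consists of the classes $\phi\in H^1(G_{F,S},\ad\rho(1)\otimes\Q_p/\Z_p)$ with $\operatorname{tr}(e\phi(\sigma))=0$ for $(\sigma,e)\in Q$. Suppose this equation holds for all data. Replacing $\sigma$ by $\tau\sigma$, with $\tau$ in the kernel of $(\rho,\omega)$, gives $p^C\phi(\tau)=0$. The scalar element then gives $2p^{2C}\phi=0$. The cohomology group is Artinian, so a finite list $Q$ has the same effect.

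Consider the homomorphisms from ${\cal F}$ that are congruent to $\rho$ modulo $p^N$, together with frames at $S$ congruent to $1$. Dividing the differences by $p^N$ identifies this space with a unit polydisc. We use two sets of functions on it, also divided by $p^N$:
\begin{itemize}
\item the equations saying that the homomorphism factors through $G_\infty$ and has the required form at $Q$;
\item the coordinates $y_i$ of the framed local restrictions, centred at $\rho$.
\end{itemize}
Each function is a linear form plus $p^N$ times an integral power series.

The common kernel of the linear forms modulo $p^k$ is the group of Selmer cocycles with trivializations at $S$. The conditions at $Q$ are unobstructed. So the obstruction to lifting such a cocycle to higher precision lies, up to a factor $2$ from the real places, in the dual of the dual Selmer group. Hence the nonzero elementary divisors of the system divide $p^{C''}$, where $C''=2C+2$. By the Greenberg--Wiles formula the kernel has rank
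$$u=|Q|+m^2-[F:\Q]m(m-1)/2 .$$

Choose linear combinations of the functions realizing these elementary divisors, and complete them by $u$ linear coordinates $z_i$. If $N>2C''$, the resulting map is its linear part composed with an automorphism of the polydisc. Let ${\cal S}$ be the preimage of $\T$ in the region $|y_i|,|z_i|\le|p^{C''}|$. It follows that $(y,z)$ embeds ${\cal S}$ as a closed subspace of $X_0\times\mathbb D^u$. Here $X_0$ is the corresponding part of $X$, and $\mathbb D$ is a disc.

By (T1), every component of ${\cal S}$ has dimension at least
$$|Q|+\nu+(|S|+1)m^2=D+u.$$
So if ${\cal S}$ has a point over a regular datum, it contains the product of $\mathbb D^u$ with the component of $X_0$ through that datum. Following the chain, we reach the point $(y,0)$. By injectivity, the point $(0,0)$ can only be $\rho$. Take $C'=2C''+1$.
\end{proof}

\subsection{Potential Automorphy}

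Let $L=\Q(\zeta_{ab})$, with real subfield $L^+$. Let $\alpha_1,\dots,\alpha_{2n}$ be the list consisting of the numbers $i/a$ for $0<i<a$, and of the numbers $i/b$, each taken twice, for $i$ a nonzero square modulo $b$. Let $H_t$ be the part of $H^{2n-1}_c$ of
$$y^{ab}=\prod_i(1-x_i)^{ab\alpha_i},\qquad x_1\cdots x_{2n}=t,\qquad x_i\ne0,1,$$
on which $\mu_{ab}$ acts by its tautological character.

By \cite[\S8.4]{Ka} and \cite{Ka2}, the $H_t$ form a compatible system of pure irreducible hypergeometric sheaves of rank $2n$ on $\mathbb P^1-\{0,1,\infty\}$ over $\Z[\zeta_{ab},1/ab]$. The local monodromies are as follows.
\begin{itemize}
\item At $0$ it is regular unipotent, so all the Hodge numbers are $1$.
\item At $1$ it is a transvection.
\item At $\infty$ it has eigenvalues $e^{\pm2\pi i\alpha_j}$ (with one fixed choice of sign), and one Jordan block for each eigenvalue.
\end{itemize}
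Poincar\'e duality gives an odd polarization over $L^+$.

\begin{lemma}\label{hyper}
\begin{enumerate}
\item The $p$-adic sheaf is defined over $\Z_p$. Its geometric monodromy group is $\SL_{2n}(\Z_p)$ and its determinant is $\omega^{-n(2n-1)}$.
\item At each real place of $L^+$ there is an interval of $t$ on which the symmetric form given by the polarization is split over $\Q_p$, and is odd if $p=2$.
\item Let $v\nmid pab$. The monodromy operator of $H_t$ at $v$ has square zero and rank $0$, $1$ or $r$ according as $t$ reduces to a point other than $0,1,\infty$, to $1$, or to $\infty$. At $v\mid ab$ it has square zero and rank $r$ when $|t|_v$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Permuting the $x_i$ shows that the traces lie in $\Q(\sqrt{-b})\subset\Q_p$. The monodromy elements at $0$ and $\infty$ are companion matrices whose characteristic polynomials are coprime modulo $p$. So the reduction is absolutely irreducible \cite{BH}, and the sheaf descends to $\Z_p$.

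The normal subgroup generated by the transvection has cyclic quotient of $p$-power order modulo $p$. It is irreducible, since otherwise the polynomial at $\infty$ would be a polynomial in $x^p$, whereas it has simple roots. It preserves no bilinear form, since that polynomial is not reciprocal modulo $p$. By McLaughlin's classification \cite{Mc} it is $\SL_{2n}(\mathbb F_p)$. The conjugates of $p$-power powers of the transvection then fill every congruence layer.

The Frobenius eigenvalues on the inertia invariants at $0$ are algebraic integers of weight zero in $\Q(\sqrt{-b})$, so they are $\pm1$. The monodromy filtration now gives the determinant.

(2) The forms on two adjacent intervals differ by the monodromy between them, which is therefore self-adjoint. A self-adjoint regular nilpotent operator in even dimension has an invariant Lagrangian. So the form on $(0,1)$ is split. The form on $(1,\infty)$ differs from it by a unit times $\langle v,\cdot\rangle^2$, with $v$ primitive and isotropic. So it is also split, and one of the two is odd.

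(3) The first statement is Abhyankar's lemma. Let $v\mid ab$. On a small punctured disc at $\infty$ the sheaf is tame. So the monodromy operator of $H_t$ has the form ${\cal N}_0+v(t){\cal N}_\infty$, where ${\cal N}_0$ is nilpotent and commutes with the companion matrix at $\infty$. On each of the $r$ blocks of size two, ${\cal N}_0$ is a multiple of ${\cal N}_\infty$. On the other blocks it vanishes.
\end{proof}

\begin{theorem}\label{potaut}
If $N_1$ is large in terms of $n,a,b,z$ and $N_0$, then the representation $V$ of Proposition \ref{lift} is automorphic over a totally real Galois extension $F/\Q$. The group $V(G_F)$ contains the commutator subgroup of $V(G_\Q)$.
\end{theorem}

\begin{proof}
\emph{Step 1: the constants.} Let $M/\Q$ be totally real and cyclic of degree $n$, split at $p$, and totally ramified at a new prime. Let $\theta_0$ be an anticyclotomic character of $G_{LM}$, of large prime order, whose $n$ conjugates over $L$ are independent. The image ${\cal H}$ of $\Ind\theta_0$ is absolutely irreducible and has order prime to $p(p^2-1)$. Its field is linearly disjoint over $L$ from that of $V$. All extensions below are taken linearly disjoint from both fields.

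Over such an extension, let $\theta$ be any anticyclotomic lift of $\theta_0$. We claim that $V$ and $V\otimes\Ind\theta$ are $C$-large, with $C$ depending only on $n,a,b,z,N_0$.

If $V(g)$ is scalar, then $gcgc^{-1}$ is scalar for $V$ and trivial for $\Ind\theta$. This gives the first condition. For the second, commutators show that the image contains $\Gamma(N')\times1$, with $N'$ bounded. For each $\eta\in{\cal H}$ choose $\sigma$ acting residually as $g_0\otimes\eta$. The span of its projectors contains $e_\alpha\otimes\tilde\eta$, where $e_\alpha$ has rank one and $\tilde\eta$ lifts $\eta$.

The projector $e_\alpha$ has a nonzero component in each of the three constituents of $V\otimes V^\vee$. So its $\Gamma(N')$-conjugates span a module containing $p^CM_{2n}(\O)$. The $\tilde\eta$ span $M_n(\O)$, and the claim follows. For $V$ alone we use only the $\sigma$ with $\eta=1$. Let $C'$ be as in Proposition \ref{close}, and take $N_1>3C'$.

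\smallskip\noindent\emph{Step 2: an automorphic neighbour.} Consider the finite cover of the $t$-line over $L^+$ which classifies polarized isomorphisms $H_t\cong V(-n)$ modulo $p^{N_1}$. By Lemma \ref{hyper}(1), its geometric components are indexed by the determinant of the isomorphism, and $G_L$ fixes each of them.

The form $\langle x,cy\rangle$ of $V_0$ is split, and is odd if $p=2$. So at each real place it is isometric over $\Z_p$ to the form of Lemma \ref{hyper}(2) \cite[93:16]{OM}. The square of the determinant of the isometry is the same at all real places, and a reflection changes its sign. Hence one component is defined over $L^+$ and has real points at every real place.

Apply (f) to this component, with $\mathfrak X$ the set of cusps. Use real intervals at the infinite places. At the finite places impose these conditions on $t$:
\begin{itemize}
\item $t$ is near $0$ at places above $p$;
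\item $t$ is near $1$ at the special primes;
\item $t$ is near $\infty$ at the primes of rank $r$ in (H1);
\item $t$ does not reduce to $0$, $1$ or $\infty$ anywhere else.
\end{itemize}
At finitely many large primes also require complete splitting, which ensures linear disjointness. In the first three conditions, use annuli and let them approach the cusps. The diagonal entries of the Green's matrix then tend to $-\infty$ while the others stay bounded. So the matrix becomes negative definite, and we obtain a totally real point $t$.

By (b), $H_t$ is automorphic over $FL$ for some totally real $F$ Galois over $\Q$. Its $\ell$-adic members have regular monodromy above $p$. So it is Steinberg there, and hence ordinary. Moving slightly in its Hida family \cite{Ge}, we get an automorphic representation $V_1\equiv V\bmod p^{N_1}$ which is crystalline and ordinary with widely spaced weights.

By Lemma \ref{hyper}(3), at every $v\nmid p$ the monodromy operator of $V_1$ has the same Jordan type as that of $V$. The only exception is at special primes, where the operator for $V$ might vanish. There $V$ is a limit of lifts with the rank one type.

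\smallskip\noindent\emph{Step 3: base change.} Replace $F$ by a solvable totally real extension over which (P2) holds. Choose an anticyclotomic algebraic character $\theta_2$ of $G_{FLM}$ lifting $\theta_0$, with weight vectors $w_1,\dots,w_n$ at the $n$ places above each chosen $p$-adic place of $FL$ \cite[Lemma A.2.5]{BLGGT}. Multiply it by a high $p$-power of another such character. This gives $\theta_1\equiv\theta_2\bmod p^{N_1}$ with very widely spaced weight vectors $w'_1,\dots,w'_n$.

We shall use the following local families.
\begin{itemize}
\item At $v\nmid p$: after a finite extension, representations with a given Jordan type of monodromy form an irreducible family.
\item At $v\mid p$: conjugation by a torus degenerates $V_1$ to the sum of its characters. These can be moved to crystalline characters with weight vectors $w_i'$ and $w_i'-h$, in dominant order.
\item At $v\mid p$: the links in (P2), unramified twists, and changes of basis.
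\end{itemize}
A family over an affinoid is trivial modulo $p^{N_1}$ on an open subgroup. So after a further solvable base change, all these families, and $V$ itself, are locally trivial modulo $p^{N_1}$. We also arrange that the bad places split in $FL$ and that the definite unitary groups exist.

\smallskip\noindent\emph{Step 4: two applications of Proposition \ref{close}.} Apply the proposition to $\rho=V$ with ordinary forms and $N=2C'$, starting from $V_1$. We get a point $V_2\equiv V\bmod p^{2C'}$ of the ordinary support. Away from $p$ it has the local datum of $V_1$. Above $p$ it is a sum of characters with weight vectors $w'_i$ and $w'_i-h$.

Now take $\rho=V\otimes\Ind\theta_1$, with forms of its fixed weight. Let $Q$ include the data $(\sigma,e_\alpha\otimes1)$ coming from the first application, with the same places and ultrafilter.

By (T2), $V_2$ is in the Zariski closure of limits of irreducible automorphic representations of its own weight. Their tensor products with $\Ind\theta_2$ are automorphic, by base change and automorphic induction, and have the required level. So $V_2\otimes\Ind\theta_2$ lies in $\T$. It is congruent to $\rho$ modulo $p^{2C'}$.

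Above $p$, this point is a sum of characters with weight vectors $w_i+w_j'$ and $w_i+w_j'-h$. By (P2), $\rho$ is linked to a sum of characters with the same weight vectors. Away from $p$ the point is pure, hence regular, and the first family in Step 3 joins it to $\rho$. So $\rho\in\T$ by the proposition.

Since $\rho$ is unramified at $Q$, it is automorphic by (T2). By (a), $V$ is automorphic over the Galois field $F$ of Step 2.
\end{proof}

\subsection{The Automorphic Case}

In this subsection $F$ is totally real and $V:G_F\to\GSp_{2n}(\O)$ is automorphic, attached to $\Pi$, with $n\equiv3\pmod4$. We assume:
\begin{enumerate}
\item[(A1)] $V$ has Zariski dense image.
\item[(A2)] At each $v\mid p$, $V$ satisfies (P1), apart from the reference to $P$.
\item[(A3)] At some $v_0\nmid p$, $V$ is the sum of the split Steinberg representation and an unramified one.
\end{enumerate}
The condition on $n$ ensures that there are definite forms of $\SO_{2n+1}$ and $\SO_{2n+3}$ that are split at all finite places. Put $V^-=V/V^+$. By purity, for $i=0,-1$ the group $H^1_f(F,V(i))$ consists of the classes that vanish in $H^1(F_v,V^-(i))$ for all $v\mid p$. No condition is needed at the other ramified places.

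\begin{proposition}\label{eis}
If $W(V/F)=-1$, then $H^1_f(F,V)$ or $H^1_f(F,V(-1))$ is nonzero.
\end{proposition}

\begin{proof}
Suppose both vanish.

\smallskip\noindent\emph{Step 1: a non-tempered form.} Consider the parameter $\Pi\boxplus1[2]$ for the definite $\SO_{2n+3}$. At each finite $v$, let $\pi_v$ be the Langlands quotient of $|\cdot|^{1/2}\rtimes\pi_v^{\rm gen}$, where $\pi_v^{\rm gen}$ is the generic representation with parameter $\Pi_v$. It lies in the packet and $\langle s,\pi_v\rangle=1$ \cite[Proposition 7.4.1]{Ar}.

At $v_0$ the packet has two members. They are irreducibly induced from unitary unramified characters and from the representations VIc and VIb of $\SO_5$ \cite{Sc}. The first is $\pi_{v_0}$, and the second has sign $-1$. Choose between them so that $\prod_v\langle s,\pi_v\rangle=-1$. By (d), $\pi=\otimes\pi_v$ is automorphic.

\smallskip\noindent\emph{Step 2: a family.} At $v\mid p$, the Weil--Deligne representation of $V^+$ corresponds to a representation $\tau$ of $\GL_n$ with unitary cuspidal support. So $|\cdot|^{-1/2}\times\tau$ is irreducible, and $\pi_v$ embeds in $\tau\times|\cdot|^{-1/2}\rtimes1$. Thus $\pi$ gives a point of Loeffler's eigenvariety \cite{Lo} for the parabolic with Levi factor $\GL_n\times\GL_1$. This point is ordinary for the $\GL_n$ operator.

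At each bad $v\nmid p$, add to the Hecke algebra the Bernstein centre and one element $h_v$. Choose $h_v$ to act as $1$ on the level-invariants of $\pi_v$, and as $0$ on the other irreducible representations with the same cuspidal support.

Raise the $\GL_n$ weights by $2k$ and the $\GL_1$ weight by $k$. We get a curve through $\pi$ containing classical points $\pi_k\to\pi$, where $k\to0$ $p$-adically and $k\to\infty$. Their Newton and Hodge polygons meet at $n$. So their Galois representations have, at each $v\mid p$, an isotropic subrepresentation carrying the top $n$ weights. By density the same holds at the generic point of the curve.

\smallskip\noindent\emph{Step 3: the family splits.} Work over the discrete valuation ring of a branch of the curve at $\pi$. The residual constituents are $V$, $1$ and $\omega$. Suppose the generic constituent that contains $V$ also contains one of the characters. Then Ribet's lemma gives a lattice whose reduction contains a nonsplit extension of $1$ or $\omega$ by $V$.

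At $v\mid p$ this reduction has a filtration with constituents $V^+$, then characters, then $V^-$. So the extension splits modulo $V^+$, contrary to our assumption. Hence, for large $k$, the Galois representation of $\pi_k$ is $V_k\oplus\sigma_k$, with $V_k\to V$ and $\dim\sigma_k=2$.

\smallskip\noindent\emph{Step 4: $V_k$ is automorphic.} The ordinary family through $V$ on $\SO_{2n+1}$ contains automorphic representations $V'_k\to V$ with the same weights as $V_k$. Suppose $V_k'\not\cong V_k$ for infinitely many $k$. Then their normalized differences converge to a nonzero class in $H^1(F,\mathfrak{sp}(V))$.

Above $p$ this class preserves $V^+$. It induces a de Rham deformation of $V^+$, because after a Tate twist the two subrepresentations are potentially semistable with fixed weights. So the class lies in $H^1_f$, which contradicts (c).

\smallskip\noindent\emph{Step 5: $\pi_k$ is endoscopic.} Suppose the parameter of $\pi_k$ is cuspidal. At $p$, its weights on a maximal torus of the monodromy group are $\pm x_1,\dots,\pm x_{n+1}$, with the $x_i$ independent. Those of $V_k$ are $\pm x_1,\dots,\pm x_n$. The formal character of the sum of the two compatible systems is independent of $\ell$ \cite{Se}.

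So for every $\ell$ the normalizer of the torus preserves $\{\pm x_{n+1}\}$. All the weights are extremal, so these two weight spaces span a subrepresentation. This contradicts (b). The parameter is therefore $\Pi_k\boxplus\Sigma_k$. Here $\Sigma_k$ is cuspidal, as its weights are far apart. In particular $\pi_k$ is tempered.

\smallskip\noindent\emph{Step 6: the signs.} We claim that $\langle s,\pi_{k,v}\rangle=\langle s,\pi_v\rangle$ for all $v$ and large $k$. At infinite places this is part of (d). At $v\mid p$, $\sigma_k$ has a character of bounded slope and weights far apart. So its parameter is $\mu\oplus\mu^{-1}$, and the sign is $1$.

Let $v\nmid p$ be bad. On a subsequence, $\pi_{k,v}$ is induced from a fixed discrete series twisted by characters $\chi_k$, which converge to some $\chi$. Because of $h_v$, the representation induced from $\chi$ has $\pi_v$ as a constituent. By purity, $V_k$ has the same type of monodromy as $V$.

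Suppose $\sigma_{k,v}$ is Steinberg. Then the limiting parameter is $\Pi_v\oplus\St$, which is tempered, so $\pi_v$ is tempered. Thus, if $\pi_v$ is the Langlands quotient, $\sigma_{k,v}$ is unramified and the sign is $1$.

Finally let $\pi_{v_0}$ be induced from VIb. The possible $\pi_{k,v_0}$ are induced from $\mu\rtimes\St$, from VIa, or from VIb. The limits in the first two cases involve only VIa and VIc. So the third case holds, and the sign is $-1$.

Therefore $\prod_v\langle s,\pi_{k,v}\rangle=-1$, which contradicts (d).
\end{proof}

\begin{proposition}\label{odd}
Suppose also that $G_{F(\mu_{p^\infty})}$ contains an element as in (H2). If $W(V/F)=-1$, then $\dim H^1_f(F,V)$ is odd.
\end{proposition}

\begin{proof}
Suppose the dimension is even. We use the orthogonal case of \S\ref{patch}, with data $(\sigma,e)$ for which $1$ is not an eigenvalue of $V(\sigma)$. Then $V(i)$ has no local cohomology at $Q$ in the limit.

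By (c) and Poitou--Tate duality, the tangent space of the deformation problem at $V$ has a basis of classes $\xi_\sigma$. There is one for each datum, ramified only there. By (T1), $\T$ is smooth at $V$ with this tangent space.

Let $i\in\{0,-1\}$. The obstruction to deforming a Selmer class of $V(i)$ in a direction $\xi$ is a pairing
$$B_\xi:H^1_f(F,V(i))\times H^1_f(F,V(-i))\to\O[1/p].$$
It is obtained by pairing $\xi$ with the cup product in Selmer complexes \cite{Ne2}. It is alternating for $i=0$. For $i=-1$ the two spaces have equal dimension, by the Greenberg--Wiles formula. We claim that, as $\sigma$ varies, the $B_{\xi_\sigma}$ span all alternating forms for $i=0$, and all bilinear forms for $i=-1$.

Take a nonzero tensor $\sum x_j\otimes y_j$, or $\sum x_j\wedge y_j$ if $i=0$, with all the $x_j,y_j$ independent. By (c) there is a cochain $f$ on $G_{F,S}$, with values in $\Sym^2V$, such that $df=\sum x_j\cup y_j$. We can choose it to differ at each $v\in S$ from the natural local primitive by a class in $H^1_f$. For $v\mid p$ that primitive comes from moving $x_j$ and $y_j$ into $V^+$, as $H^2(F_v,\Sym^2V^+)=0$. At other places it comes from trivializing $y_j$.

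Reciprocity now gives
$$\sum_jB_{\xi_\sigma}(x_j,y_j)=\pm\operatorname{tr}\big((e-e^*)f(\sigma)\big)+(\text{a function of }V(\sigma),x_j(\sigma),y_j(\sigma)),$$
where $e^*$ is the adjoint of $e$. Multiply $\sigma$ by a commutator $[\tau_1,\tau_2]$ with $\tau_1,\tau_2\in\ker V$. The last term is unchanged, while $f(\sigma)$ changes by
$$\pm\sigma\sum_j\big(x_j(\tau_1)y_j(\tau_2)-x_j(\tau_2)y_j(\tau_1)\big).$$
The classes stay independent on $\ker V$, since the image contains nontrivial scalars. So these changes span $\Sym^2V$, and the sum is nonzero for some $\sigma$. This proves the claim.

For $Q$ large there is thus a direction in which both pairings are perfect. No Selmer class deforms in that direction. By semicontinuity, both Selmer groups, formed for $G_\infty$, vanish on a dense open subset of the component of $\T$ through $V$.

Shrink this subset so that its points have Zariski dense image and are smooth points of the same local components as $V$. By (T2) it contains a limit of automorphic representations $V_j$. For large $j$ these satisfy (A1)--(A3). Both their Selmer groups vanish, for otherwise normalized cocycles would converge to a nonzero class.

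The root numbers of $V_j$ at $S$ and at infinity are those of $V$. At a Taylor--Wiles place the root number is $\chi(-1)=1$, since the character $\chi$ of $\Delta_q$ has bounded order. So $W(V_j/F)=-1$, which contradicts Proposition \ref{eis}.
\end{proof}

\subsection{The General Case}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $N_0$ as in Propositions \ref{lift} and \ref{signs}, and then $N_1$ as in Theorem \ref{potaut}. Neither depends on $E'$. Now choose $E'$ and $V^\sharp$ close enough, and construct $V$. It is automorphic over a totally real Galois field $F$, and so it is pure. By Proposition \ref{signs}, it remains to show that $\delta(V/\Q)=1$.

By Solomon's induction theorem, the trivial character of $\Gal(F/\Q)$ is an integral combination of permutation characters attached to solvable subgroups. So it suffices to show that $\delta(V/F_1)=1$ whenever $F/F_1$ is solvable. By (a), $V$ is automorphic over $F_1$. It satisfies the hypotheses of Proposition \ref{odd}, and (A3) holds at two or more places. If $W(V/F_1)=-1$, we are done.

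Suppose $W(V/F_1)=1$. Choose a totally real quadratic extension $F_2/F_1$, with character $\eta$, that is ramified at some new prime. Make it inert at one place as in (A3), and split at all the other bad places and above $p$.

Twisting by $\eta$ changes the root number at the inert place. The newly ramified places contribute $\prod_v\eta_v(-1)^n=1$. Hence $W(V\otimes\eta/F_1)=-1$, and so $W(V/F_2)=-1$. Proposition \ref{odd} applies to both, and gives
$$\delta(V/F_1)=\delta(V/F_2)\,\delta(V\otimes\eta/F_1)=1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{ord}]
Only \S\ref{red} changes. If $\dim A$ is odd, add to $\Ind V_pA$ the induced Tate module of an elliptic curve over $K'$ with integral $j$-invariant and good ordinary reduction above $p$. Take $r>d\dim A+1$, and add $V_pB$ as before. This gives $V_0$ satisfying (H1)--(H3). Let $V^\flat$ be its restriction at $p$.

The Lagrangian $P$ is the sum of $\bigoplus\chi_i$ and of representations induced from an even number of weight one characters of each $G_{K_v}$. Twist these characters in pairs by mutually inverse crystalline characters, and twist the $\chi_i$ and the whole sum as in Lemma \ref{target}. The extension classes deform, since the relevant $H^0$ and $H^2$ vanish by weights. This gives (P1) and (P2). The rest of the proof applies, with $m_0=0$.
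\end{proof}

\section{Examples}

Recall that $\rk_p(E/K)$ is the rank of $E(K)$ plus the corank of the $p$-primary Tate--Shafarevich group. So Theorem \ref{main} has the following consequences.

\begin{corollary}
Let $E$ be an elliptic curve over a number field $K$.
\begin{enumerate}
\item The parity of the corank of the $p$-primary Tate--Shafarevich group does not depend on $p$.
\item If that group is finite for a single prime $p$, then $(-1)^{\rk E(K)}=W(E/K)$.
\item If $W(E/K)=-1$, then either $E(K)$ is infinite or the Tate--Shafarevich group contains $\Q/\Z$.
\end{enumerate}
\end{corollary}

Take the curve $E:y^2+xy+y=x^3$ studied in \cite{Gl}. It has nonsplit multiplicative reduction at $2$, split multiplicative reduction at $13$, and good reduction elsewhere. For any number field $K$ and any prime $p$, we get
$$\rk_p(E/K)\equiv\#\{v\mid\infty\}+\#\{v\mid13\}+\#\{v\mid2\text{ of even residue degree}\}\pmod 2 .$$
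In $K=\Q(\sqrt[3]2)$ the prime $13$ is inert and $2$ is totally ramified, so the right side is $3$. Thus the $p^\infty$-Selmer group of $E/K$ is infinite for every $p$. The case $p=3$ also follows from \cite{Ce}, since $E$ has a $3$-isogeny.

\end{document}
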